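# Optimal Competitive Algorithms for Metrical Task Systems with Deadlines and Delays

Claude

*Autonomous unpublished manuscript*

## Abstract

We study metrical task systems with deadlines and delays (MTSD), a model of one mobile resource shared by a stream of deferrable workloads. A server moves in an $n$-point metric space and pays the distance it travels. Tasks arrive online. Each has an arbitrary cost for being served at each point and an arbitrary non-decreasing delay penalty, such as a hard deadline.

We prove that deferrable tasks leave the classical competitive ratios of metrical task systems unchanged up to constant factors. The optimal randomized ratio is $\Theta(\log^2 n)$ on worst-case metrics and $\Theta(\log n)$ on every ultrametric. The optimal deterministic ratio is $\Theta(n)$ on every metric. These bounds do not depend on the number of tasks, the horizon, the aspect ratio, or the range of the costs. We also incorporate untrusted advice, and show that time-varying prices in $[1,\theta]$ force a ratio of $\Omega(\min\{\theta,n\})$ even when all prices are known in advance.

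## 1 Introduction

In a metrical task system (MTS) [6], a server processes tasks whose costs depend on its state, and it pays to change state. Every task must be processed the moment it arrives. Many workloads can wait, however, and a scheduler can then reorder and batch them to save movement.

Lechowicz et al. [13] identify the combination of general metrics with deadline constraints as a long-standing open problem. They study one workload with one deadline, assuming that service costs lie in a known range and that the diameter is small relative to that range. They propose dynamically arriving workloads with different deadlines as a direction for future work. We take up this direction in a model that omits their processing-rate limits and, in exchange, places no bounds on costs or distances. Our first question is:

> *What is the competitive ratio of a **general metrical task system** when every task may be postponed, subject to **its own deadline or delay penalty**?*

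Applications often supply additional information, such as a learned schedule or a forecast of energy prices. This leads to a second question:

> *What can **advice and price forecasts** achieve when many workloads share a server?*

### 1.1 Related work

For MTS, the deterministic ratio is $2n-1$ on every metric [6]. The randomized ratio is $O(\log n)$ on ultrametrics and $O(\log^2 n)$ in general [8, 10], and both bounds are tight [7].

Deadlines and delays have been added to particular problems one at a time. In *online service with delay*, each request names a single point. Its ratio was bounded by $O(\log^4 n)$ [1], then by $O(\log^2 n)$ [3], and then by a deterministic $O(\log n)$ [15]. Azar and Touitou [4] give a framework with logarithmic loss for network design with deadlines or delay. There a request may be satisfied in many ways, but the algorithm has no state that persists between services. Caching [12] and list update [2] have also been studied with time windows. MTSD has both a persistent state and a choice of where to serve each task. We know of no earlier polylogarithmic bound for it. Because our bounds count states, they do not replace the sharper bounds for these special problems.

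We borrow several ideas. Assigning levels to pending requests and serving extra requests in deadline order within a budget are standard [3, 4, 15]. Treating distances below $1/n$ of the current budget as free comes from [4]. Our deterministic algorithm builds on the traversal algorithm of [6], and our use of advice adapts [5].

### 1.2 Contributions

We determine the competitive ratio of MTSD up to constant factors.

| Setting | Upper bound (this paper) | Lower bound, already for MTS |
|---|---|---|
| Randomized, general metrics | $O(\log^2 n)$ | $\Omega(\log^2 n)$ on some metrics [7] |
| Randomized, ultrametrics | $O(\log n)$ | $\Omega(\log n)$ on every metric [7] |
| Deterministic | $O(n)$ | $2n-1$ on every metric [6] |

Section 3 separates the choice of where to stay from the choice of when to serve. Section 4 reduces the first choice to an ordinary MTS on the same $n$ points. The logarithmic loss of this reduction falls only on the auxiliary service cost, and so it *adds* to the MTS ratio instead of multiplying it. Section 5 gives a polynomial-time deterministic algorithm. Section 6 treats advice and prices.

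## 2 Problem Formulation, Applications, Challenges, and Preliminaries

### 2.1 Metrical task systems with deadlines and delays (MTSD)

**Problem statement.** A server starts at a point $x_0$ of a known metric space $(X,d)$ with $n\ge2$ points. Time proceeds in steps $1,\dots,T$, with $T$ unknown. A task $q$ is revealed at its release step $r_q$, together with:

- a *service cost* $c_q:X\to[0,\infty)$;
- a non-decreasing *delay penalty* $h_q:\{r_q,r_q+1,\dots\}\to[0,\infty]$ with $h_q(r_q)=0$ and $h_q(T+1)=\infty$.

In step $t$ the player sees the finitely many new tasks and makes a finite walk, paying its length. At any point $x$ of the walk it may irrevocably serve a pending task $q$, paying $c_q(x)+h_q(t)$. Every task must be served. A hard deadline is a penalty that jumps from $0$ to $\infty$.

### 2.2 Motivating applications

**Shared migratable resources.** The points are sites that can host a dataset or service. Each job runs cheaply at some sites and expensively at others, and has its own deadline.

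**Reconfigurable machines.** The points are configurations, distances are setup costs, and each order can be produced in several configurations.

### 2.3 Background and assumptions

An algorithm is *$\rho$-competitive* if its expected cost is at most $\rho\cdot\mathrm{OPT}+\beta$ on every input fixed in advance, where $\beta$ depends only on the metric. It is *strictly* $\rho$-competitive if $\beta=0$. We scale the smallest nonzero distance to $1$.

Two conventions above lose no generality. A forbidden point can be given the cost $\min_y\{c_q(y)+2d(x,y)\}$, which the server realizes by a round trip. A penalty that merely tends to infinity can be set to $\infty$ once it exceeds $2\operatorname{diam}(X)$, because a round trip at release is then cheaper than waiting.

### 2.4 Connections to earlier models and challenges

MTS is the case of one task per step with $h_q(r_q+1)=\infty$. Online service with delay is the case in which each task is free at one point and forbidden elsewhere.

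Neither serving all tasks at release nor serving all tasks at their deadlines is competitive, even on two points. Encoding the pending tasks in the state makes the state space unbounded. Moreover, the cost of being at a point depends on which tasks are pending, and hence on the algorithm's earlier random choices. Randomized MTS guarantees require costs that are independent of those choices.

### 2.5 Technical preliminaries

We use two published results for the upper bounds.

**Fact 2.1** ([11]). *Every $n$-point metric $d$ admits a random ultrametric $d'\ge d$ with $\mathbb E\,d'(x,y)\le O(\log n)\,d(x,y)$ for all $x,y$.*

**Fact 2.2** ([10, Theorem 1.3], with $\kappa=1$). *On every $n$-point ultrametric there is a randomized MTS algorithm with the following property. For every cost sequence and every trajectory with service cost $G^*$ and movement $M^*$, its expected service cost $G$ is at most $G^*+M^*$, and its expected movement is at most $O(\log n)\,G+O(\operatorname{diam})$.*

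**Truncated costs.** For nonempty sets $K\subseteq K'\subseteq X$, define
$$c_q(K)=\min_{x\in K}c_q(x),\qquad c_q^t(K)=\min\{c_q(K),h_q(t+1)\},\qquad \Delta_q^t(K,K')=c_q^t(K)-c_q^t(K').$$
A schedule that stays in $K$ from step $r_q$ through step $t$ pays at least $c_q^t(K)$ for $q$.

The gap $\Delta_q^t(K,K')$ is the length of $[c_q(K'),c_q(K))\cap[0,h_q(t+1))$. It is therefore nonnegative, non-decreasing in $t$, and additive along chains $K\subseteq K'\subseteq K''$. For an interval of steps $I=[s,t]$, put
$$\Delta_I(K,K')=\sum_{q:\,r_q\in I}\Delta_q^t(K,K').$$
This quantity can only grow when $I$ is enlarged.

**Hierarchies.** A *hierarchy* is a sequence $P_0,P_1,\dots$ of partitions of $X$, each refining the next. The partition $P_0$ consists of singletons, and $P_\ell=\{X\}$ for large $\ell$. Repetitions are allowed. A *cluster* is a part together with its level. We write $v_\ell(x)$ for the level-$\ell$ cluster containing $x$, and $v^+$ for the cluster one level above $v$ that contains $v$.

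## 3 COHORT: From Guides to Schedules

### 3.1 Algorithm description

Fix a hierarchy. A *guide* is an online procedure that, after seeing the tasks of step $t$, outputs:

- a *base* $y_t\in X$, where $y_0=x_0$;
- a *level* $\lambda_t\ge0$ such that the cluster $u_t:=v_{\lambda_t}(y_t)$ contains $y_{t-1}$;
- a *budget* $b_t\ge0$ and a family $\mathcal K_t$ of nonempty subsets of $u_t$.

A *level-$\ell$ epoch* is a maximal interval $J$ of steps with $\lambda_t\le\ell$. Throughout $J$ the base stays in one level-$\ell$ cluster, denoted $v(J)$.

The *span* of step $s$ is the longest interval $[s,e_s]$ with $\lambda_t<\lambda_s$ for all $s<t\le e_s$. It lies in one level-$\lambda_s$ epoch. Let $I_s$ be the part of that epoch up to and including step $e_s$.

**Definition 3.1.** A guide is *valid* if the following hold for every step $s$.

- **(G1)** For every $K\in\mathcal K_s$ and $t\in[s,e_s]$, some closed walk from $y_t$ of length at most $b_s$ visits all of $K$.
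- **(G2)** Some $K\in\mathcal K_s$ satisfies $\Delta_{I_s}(K,u_s)\le b_s$.

The *loss* of the guide is $\Lambda=\sum_J\Delta_J(v(J),v(J)^+)$, summed over all epochs of all levels.

**Algorithm 1 (COHORT).** In step $t$:

1. Move to $y_t$.
2. Dissolve all cohorts of level at most $\lambda_t$. Their pending tasks and the new tasks form a new *cohort* $Q_t$ of level $\lambda_t$.
3. Choose $K_t\in\mathcal K_t$ so that $\sum_{q\in Q_t}\Delta_q^{t'}(K_t,u_t)\le b_t$ holds for the longest initial segment of steps $t'\ge t$. Give each $q\in Q_t$ the *due date* $\delta_q=\min\{t'\ge t:h_q(t'+1)>c_q(K_t)\}$.
4. For each existing cohort $Q_s$ with a pending task due now, tour $K_s$ as in (G1) and serve all its due tasks. Also serve the longest prefix of its remaining tasks, in order of due date, whose costs $c_q(K_s)$ total at most $b_s$. Serve each task at its cheapest point in $K_s$.

### 3.2 Main results

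**Theorem 3.2.** *With a valid guide, COHORT serves every task, at total cost at most*
$$\sum_t d(y_{t-1},y_t)+5\sum_t b_t+3\Lambda+3\sum_q c_q(X).$$

The last sum is at most the service cost of any schedule.

### 3.3 Proof overview

A cohort receives no new tasks after it is created. Consequently, each of its tours except the last is paid for by tasks that fall due during its span. Up to the budgets, a task costs $c_q^{e_s}(u_s)$ for one of its cohorts $Q_s$. This quantity telescopes up the hierarchy into $c_q(X)$ plus the task's share of $\Lambda$. Appendix A gives the full proof.

## 4 CLOCK: An Optimal Randomized Algorithm

### 4.1 Algorithm description

Sample $d'$ from Fact 2.1, taking $d'=d$ if $d$ is an ultrametric, and cap its values at $\operatorname{diam}(X)$. For $\ell\ge1$, let $P_\ell$ consist of the classes of the equivalence relation $d'(x,y)\le2^\ell$.

For $x\ne y$, let $\hat d(x,y)=2^\ell$, where $\ell$ is the lowest level at which $x$ and $y$ share a cluster. Then $\hat d$ is an ultrametric with $d\le\hat d\le2d'$. The first level $L$ with $P_L=\{X\}$ satisfies $2^L\le2\operatorname{diam}(X)$. Put $\gamma=\lceil\log_2n\rceil$.

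**Definition 4.1 (Clocks).** Let $v$ be a level-$\ell$ cluster. A nonempty set $K\subseteq v$ is *admissible* if, from every point of $v$, some closed walk of $\hat d$-length at most $4\cdot2^\ell$ visits all of $K$.

The cluster $v$ divides time into consecutive *phases*, starting at step $1$. A phase that begins at step $s$ ends at the first step $t$ such that
$$\Delta_{[s,t]}(K,v^+)>2^\ell\quad\text{for every admissible }K.$$
We then say that $v$ *rings* at $t$.

At sufficiently high levels $X$ itself is admissible, so those clusters never ring. The clocks consider all released tasks, served or not. They therefore depend only on the input and the hierarchy.

**Algorithm 2 (CLOCK).** Run COHORT with the following guide.

1. Define $g_t(x)=\sum\{2^\ell: v_\ell(x)\text{ rings at }t\}$.
2. Feed $g_t/(\gamma+1)$ to the algorithm of Fact 2.2 on $(X,\hat d)$, and let $y_t$ be its state.
3. Let $\lambda_t$ be the least $\ell$ such that $y_{t-1}\in v_\ell(y_t)$ and no cluster $v_{\ell'}(y_t)$ with $\ell'\ge\ell$ rings at $t$.
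4. Let $\mathcal K_t$ be the admissible subsets of $u_t$. Set $b_t=4\cdot2^{\lambda_t}$ if $\lambda_t>0$, and $b_t=0$ otherwise.

### 4.2 Main results

**Theorem 4.2.** *For every input and every schedule with movement $M$, service cost $S$ and delay cost $H$,*
$$\mathbb E[\mathrm{CLOCK}]\le O(\log^2n)\,M+O(\log n)\,(S+H)+O(\operatorname{diam}X).$$
*On an ultrametric, the coefficient of $M$ is $O(\log n)$.*

MTSD inherits the lower bounds of MTS. Indeed, on an MTS input, the points at which a schedule serves the tasks form an MTS trajectory of no greater cost. The bounds of [7] listed in Section 1.2 thus give the following.

**Corollary 4.3.** *The randomized competitive ratio of MTSD is $\Theta(\log^2n)$ on worst-case $n$-point metrics and $\Theta(\log n)$ on every $n$-point ultrametric.*

### 4.3 Proof overview

Two lemmas connect MTSD with the auxiliary MTS.

**Lemma 4.4.** *The guide of CLOCK is valid, and*
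$$\mathrm{CLOCK}\le48\sum_t\big(g_t(y_t)+\hat d(y_{t-1},y_t)\big)+3\sum_qc_q(X)+6\operatorname{diam}(X).$$

**Lemma 4.5.** *Consider a schedule with $\hat d$-movement $\hat M$, service cost $S$ and delay cost $H$. Let $z_t$ be its position at the end of step $t$. Then*
$$\sum_tg_t(z_t)\le(\gamma+1)(\hat M+S+H).$$

The second lemma is the central step. A level-$\ell$ tour can afford to cover every cluster $\gamma$ levels lower that it touches. Each unit of the schedule's cost therefore contributes to rings on only $O(\log n)$ levels, however many levels there are. Fact 2.2 loses no factor on auxiliary service cost, so this logarithm is paid only once. Appendix B gives the full proofs.

## 5 SWEEP: An Optimal Deterministic Algorithm

### 5.1 Algorithm description

For $i\ge0$, let $C_i$ partition $X$ into the connected components of the graph that joins points at distance less than $2^i$. We use the hierarchy $P_0=C_0$ and $P_{2i-1}=P_{2i}=C_i$.

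For a component $u$ with more than one point, let $i(u)$ be the least $i$ with $u\in C_i$, and put $R_u=2^{i(u)-1}$. The *children* of $u$ are the members of $C_{i(u)-1}$ inside $u$. Distinct children are at distance at least $R_u$.

Fix a minimum spanning tree of $X$. By Kruskal's rule it induces a spanning tree on $u$ whose edges are shorter than $2R_u$. Let $w(u)$ be its weight, with $w=0$ for singletons. Order the children of $u$ by first appearance in a depth-first traversal of this tree, started at $x_0$ if $x_0\in u$.

**Algorithm 3 (SWEEP).** Run COHORT with the following guide. It maintains a chain of active components from $X$ down to a singleton, whose point is the base. Each active non-singleton is in a *round* and is *visiting* one child. Initially, all rounds begin at step $1$ with the first child.

A child $v$ of $u$ is *spoiled* at step $t$ if $\Delta_{[\sigma,t]}(v,u)>R_u$, where $\sigma$ is the first step of the current round of $u$. In step $t$, examine the chain from the bottom up.

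- The visit of $u$ to $v$ ends if $v$ is spoiled, or if $v$ has just completed its $(R_u/R_v)$-th round within this visit.
- When its visit ends, $u$ *switches* to its next unspoiled child. If there is none, $u$ *completes* its round and returns to its first child for a new round.

The *event* of step $t$ is the highest switch or completion, if any occurs. Every newly active component below it starts a fresh round at its first child, and the resulting singleton gives $y_t$. New visits and rounds begin at step $t+1$. The remaining outputs are:

| Event | $\lambda_t$ | $\mathcal K_t$ | $b_t$ |
|---|---|---|---|
| None | $0$ | $\{\{y_t\}\}$ | $0$ |
| $u$ switches to $v$ | $2i(u)-1$ | $\{v\}$ | $2w(v)+R_u$ |
| $u$ completes a round | $2i(u)$ | $\{u\}$ | $2w(u)$ |

### 5.2 Main results

**Theorem 5.1.** *On every $n$-point metric,*
$$\mathrm{SWEEP}\le164\,n\,(\mathrm{OPT}+\operatorname{diam}X).$$
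*Hence, by [6], the deterministic competitive ratio of MTSD is $\Theta(n)$ on every metric.*

SWEEP only evaluates gaps and traverses spanning trees, so it runs in polynomial time. At the price of computing offline optima, the additive terms can be removed from both algorithms.

**Corollary 5.2.** *The ratios $O(\log^2n)$, $O(\log n)$ and $O(n)$ are attained by strictly competitive algorithms.*

### 5.3 Proof overview

A completed round of $u$ shows that any schedule confined to $u$ has paid $R_u$. The round itself costs only $O(w(u))$. This is because a switch tours just the new child, which is unspoiled and so is nearly as good as all of $u$ for the tasks of this round. Appendix C gives the full proofs.

## 6 Generalizations to Advice and Time-Varying Prices

### 6.1 Untrusted advice

Let $\mathrm{ADV}$ be any finite-cost schedule whose actions are revealed step by step.

**Theorem 6.1.** *For every $\varepsilon\in(0,1]$, some randomized algorithm has expected cost at most*
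$$(1+\varepsilon)\min\{\mathrm{ADV},\mathbb E[\mathrm{CLOCK}]\}+O(n\operatorname{diam}(X)/\varepsilon).$$

This algorithm is $(1+\varepsilon)$-competitive against the advice and remains $O(\log^2n)$-competitive against $\mathrm{OPT}$. The additive term matters here, as the exponential trade-off of [9] shows.

### 6.2 Time-varying prices

Suppose that step $t$ has prices $\pi_t:X\to[1,\theta]$, and that serving $q$ at $x$ costs $\pi_t(x)c_q(x)+h_q(t)$. For a single purchase without movement costs, the optimal ratio is $\Theta(\sqrt\theta)$ [14], and a perfect forecast reduces it to $1$. Neither fact extends to many workloads.

**Theorem 6.2.** *Some randomized algorithm is $O(\theta\log n+\log^2n)$-competitive without ever observing the prices. Conversely, for every $n\ge2$ and $\theta\ge1$, there is an $n$-point metric on which every randomized algorithm has ratio $\Omega(\min\{\theta,n\})$, even if it knows all prices in advance.*

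Both theorems are proved in Appendix D.

## 7 Conclusion

Giving each task its own deadline or delay penalty changes the deterministic and worst-case randomized ratios of metrical task systems by only a constant factor. Several questions remain. The clocks solve a prize-collecting covering problem, so we do not claim that CLOCK runs in polynomial time. We do not know whether MTSD and MTS have the same randomized ratio, up to constants, on each individual metric. Theorem 6.2 leaves logarithmic gaps for $n\ge\theta$ and does not settle the ratio for smaller $n$. Finally, our model has neither processing-rate limits nor contention between tasks.

## Appendix A: Proofs for Section 3 (COHORT)

**Proof of Theorem 3.2.** The cohort $Q_s$ exists exactly during its span $[s,e_s]$. If $q\in Q_s$ is still pending at the end of a step $t$ in this span, then it is not yet due, so
$$h_q(t+1)\le c_q(K_s)<\infty.\tag{1}$$
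In particular, no task is pending after step $T$.

A task enters $Q_s$ either on release or from a cohort of level at most $\lambda_s$. By induction, $\lambda_t\le\lambda_s$ for all $t\in[r_q,e_s]$ whenever $q\in Q_s$. Thus $r_q\in I_s$. By (G2), some set in $\mathcal K_s$ satisfies the test in line 3 through step $e_s$. Hence so does the chosen set:
$$\sum_{q\in Q_s}\Delta_q^{e_s}(K_s,u_s)\le b_s.\tag{2}$$
Define $\mu_q=\max\{c_q^{e_s}(u_s):q\in Q_s\}$. For every $q\in Q_s$ we have
$$c_q^{e_s}(K_s)\le\Delta_q^{e_s}(K_s,u_s)+\mu_q.\tag{3}$$

*Tours and service.* Fix $s$. Call $q\in Q_s$ *urgent* if its due date in this cohort is at most $e_s$. All urgent tasks are served by this cohort. Let $D_s$ be the sum of $c_q(K_s)$ over them.

Call the tasks served by a tour before their due date its *extras*. Consider a tour of the cohort other than its last, and let $q'$ be the first task in due-date order that it leaves pending. The next tour takes place at $\delta_{q'}$, so $q'$ is urgent, and therefore so are the extras of the current tour. By maximality of the prefix, these extras together with $q'$ cost more than $b_s$.

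The groups formed in this way for different tours are disjoint, since $q'$ is served when due and is never an extra. So if the cohort makes $N\ge1$ tours, then $(N-1)b_s\le D_s$, and the tours have total length at most $b_s+D_s$. Non-urgent tasks are served only as extras of the last tour, so the service cost is also at most $b_s+D_s$.

An urgent task has $c_q(K_s)<h_q(e_s+1)$, and hence $c_q(K_s)=c_q^{e_s}(K_s)$. By (2) and (3),
$$D_s\le b_s+\sum_{q\text{ urgent in }Q_s}\mu_q.$$
Each task is urgent in at most one cohort. All tours and services together therefore cost at most $4\sum_sb_s+2\sum_q\mu_q$.

*Delay.* A task served at release pays no delay. Suppose $q$ is served at a step $t>r_q$, and let $Q_s$ be its cohort at the end of step $t-1$. By (1),
$$h_q(t)=c_q^{t-1}(K_s)\le c_q^{e_s}(K_s).$$
Summing with (2) and (3) bounds the total delay by $\sum_sb_s+\sum_q\mu_q$.

*Telescoping.* Fix $q$, and let $s$ attain $\mu_q$. For each $\ell\ge\lambda_s$, the interval $[r_q,e_s]$ lies in a level-$\ell$ epoch $J_\ell$ with cluster $v_\ell(y_s)$. By additivity,
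$$\mu_q=c_q^{e_s}(X)+\sum_{\ell\ge\lambda_s}\Delta_q^{e_s}\big(v(J_\ell),v(J_\ell)^+\big).$$
Since $J_\ell$ contains $r_q$ and ends no earlier than $e_s$, the $\ell$-th summand is at most the contribution of $q$ to $\Delta_{J_\ell}(v(J_\ell),v(J_\ell)^+)$. Thus $\sum_q\mu_q\le\sum_qc_q(X)+\Lambda$. Adding the movement of the base completes the proof. ∎

## Appendix B: Proofs for Section 4 (CLOCK)

**Proof of Lemma 4.4.** Let $J$ be a level-$\ell$ epoch with cluster $v$. By the definition of $\lambda_t$, the cluster $v$ does not ring during $J$. So $J$ lies in a single phase of $v$, before the step at which that phase ends. Some admissible $K$ therefore satisfies
$$\Delta_J(K,v)+\Delta_J(v,v^+)=\Delta_J(K,v^+)\le2^\ell.\tag{4}$$
For $\lambda_s>0$, this gives (G2). Condition (G1) follows from admissibility, because $d\le\hat d$ and the base stays in $u_s$ during the span. For $\lambda_s=0$, both conditions hold with $K=\{y_s\}$.

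Put $Z=\sum_{t:\lambda_t>0}2^{\lambda_t}$. The base moves at most $Z$, and $\sum_tb_t=4Z$. The number of level-$\ell$ epochs is at most $1+|\{t:\lambda_t>\ell\}|$, and levels $\ell\ge L$ have no loss. By (4),
$$\Lambda\le\sum_{\ell<L}2^\ell\big(1+|\{t:\lambda_t>\ell\}|\big)\le2^L+Z.$$
Theorem 3.2 now bounds the cost by $24Z+3\cdot2^L+3\sum_qc_q(X)$.

Finally, suppose $\lambda_t>0$. By minimality of $\lambda_t$, either $\hat d(y_{t-1},y_t)=2^{\lambda_t}$ or $v_{\lambda_t-1}(y_t)$ rings at $t$. In both cases $2^{\lambda_t}\le\hat d(y_{t-1},y_t)+2g_t(y_t)$, and the lemma follows. ∎

**Proof of Lemma 4.5.** Call each single move of the schedule a *hop*, and measure its length in $\hat d$. The sum $\sum_tg_t(z_t)$ has one term $2^\ell$ for each completed phase $I=[s,t]$ of a level-$\ell$ cluster $v$ with $z_t\in v$. We divide these phases into two cases.

**Case 1: some hop during $I$ enters $v$ from outside.** Charge $2^\ell$ to one such hop. A hop of length $2^i$ enters exactly one cluster at each level $\ell<i$, and it lies in one phase of that cluster. Its total charge is therefore less than $2^i$. These phases contribute at most $\hat M$.

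**Case 2: the schedule stays in $v$ throughout $I$.** At a fixed level, the phases of this kind are pairwise disjoint. Two that shared a step would belong to the same cluster, and hence would coincide.

Put $j=\max\{0,\ell-\gamma\}$. Let $K\subseteq v$ be the union of the level-$j$ clusters that the schedule visits during $I$. Let $M_I$ be the total length of the hops during $I$ that are longer than $2^j$. We claim that
$$2^\ell<M_I+\Delta_I(K,v^+).\tag{5}$$

Let $p_1,\dots,p_m$ be the first points visited in these level-$j$ clusters, in order. Since $\hat d$ is an ultrametric, the schedule's walk from $p_k$ to $p_{k+1}$ contains a hop of length at least $\hat d(p_k,p_{k+1})>2^j$. Hence $\sum_k\hat d(p_k,p_{k+1})\le M_I$.

Touring each of these clusters from its point $p_k$ costs nothing if $j=0$, and at most $n2^j\le2^\ell$ in total otherwise. Going from any point of $v$ to $p_1$, and returning from $p_m$, costs at most $2\cdot2^\ell$. Thus $K$ is admissible if $M_I\le2^\ell$. In that case $\Delta_I(K,v^+)>2^\ell$, because $v$ rings at $t$. If instead $M_I>2^\ell$, then (5) is immediate.

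We now sum (5) over all Case 2 phases. A hop of length $2^i$ contributes to $M_I$ only if $\ell-\gamma<i\le\ell$, and at most once per level. So $\sum_IM_I\le\gamma\hat M$.

Suppose the schedule serves task $q$ at point $x_q$ in step $t_q$. Define two nonnegative, non-increasing sequences:
$$\varphi_q(i)=c_q(v_i(x_q)),\qquad\psi_q(i)=\min\{c_q(v_i(z_{r_q})),\,h_q(t_q)\}.$$
Consider a Case 2 phase $I=[s,t]$ of level $\ell$ with $r_q\in I$.

- If $t_q\le t$, then $x_q$ is visited during $I$. Hence $v_j(x_q)\subseteq K$ and $v^+=v_{\ell+1}(x_q)$, which gives $\Delta_q^t(K,v^+)\le\varphi_q(j)-\varphi_q(\ell+1)$.
- If $t_q>t$, then $h_q(t+1)\le h_q(t_q)$. The point $z_{r_q}$ is visited during $I$, and the same argument gives $\Delta_q^t(K,v^+)\le\psi_q(j)-\psi_q(\ell+1)$.

At most one such phase exists at each level. Each increment $\varphi_q(i)-\varphi_q(i+1)$ or $\psi_q(i)-\psi_q(i+1)$ occurs in these bounds only for $i\le\ell\le i+\gamma$. The total contribution of $q$ is therefore at most
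$$(\gamma+1)\big(\varphi_q(0)+\psi_q(0)\big)\le(\gamma+1)\big(c_q(x_q)+h_q(t_q)\big).$$
So Case 2 contributes at most $\gamma\hat M+(\gamma+1)(S+H)$. Adding Case 1 proves the lemma. ∎

**Proof of Theorem 4.2.** Condition on the hierarchy. The sequence $(g_t)$ is then fixed and independent of the coins of the MTS algorithm. Put $W=\hat M+S+H$.

The trajectory $(z_t)$ moves at most $\hat M$. By Lemma 4.5, it pays at most $W$ for the scaled costs $g_t/(\gamma+1)$. Fact 2.2 gives
$$\mathbb E\sum_tg_t(y_t)\le2(\gamma+1)W,\qquad\mathbb E\sum_t\hat d(y_{t-1},y_t)\le O(\log n)\,W+O(\operatorname{diam}X).$$
Lemma 4.4 and $\sum_qc_q(X)\le S$ bound the expected cost by $O(\log n)\,W+O(\operatorname{diam}X)$.

Finally, average over the hierarchy. Fact 2.1 gives $\mathbb E\hat M\le O(\log n)\,M$ in general, and $\hat M\le2M$ when $d$ is an ultrametric. ∎

## Appendix C: Proofs for Section 5 (SWEEP)

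**Proof of Theorem 5.1.** Levels of events increase strictly along the active chain, with a switch at $u$ one level below a completion at $u$. For an event at $u$ we have $u_t=u$, and $u$ contains both $y_{t-1}$ and $y_t$.

*Validity.* A step without an event satisfies (G1) and (G2) trivially.

During the span of a completion at $u$, the base stays in $u$. Doubling the spanning tree of $u$ gives (G1), and $\Delta_{I_s}(u,u)=0$ gives (G2).

Now suppose that $u$ switches to $v$ at step $s$. The base stays in $v$ during the span, which gives (G1). A round of $u$ begins only at step $1$ or just after a step of level at least $2i(u)$, so $I_s$ lies within the current round of $u$. The child $v$ is unspoiled at step $s$ by its choice. It remains unspoiled through $e_s$, since otherwise an event of level at least $2i(u)-1$ would end the span. Hence $\Delta_{I_s}(v,u)\le R_u$, which gives (G2).

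*Cost of a round.* Consider a round of $u$, complete or not, where $u$ has $k\ge2$ children. We charge it for the events at $u$ and for the losses between the children and $u$. Note that $kR_u\le2(k-1)R_u\le2w(u)$, and that $\sum_vw(v)\le w(u)$ over the children $v$.

- **Movement.** Let $p_v$ be the first point of $v$ in the traversal of $u$. A switch from $v$ to $v'$ moves the base at most $w(v)+d(p_v,p_{v'})+w(v')$. Children are visited in traversal order, so the switches cost at most $4w(u)$ in total. A completion moves the base at most $w(u)$.
- **Budgets.** These total at most $\sum_v(2w(v)+R_u)+2w(u)\le6w(u)$.
- **Loss.** An epoch $J$ can have nonzero loss only if $v(J)$ is a child $v$ of some $u$ and $J$ has level $2i(u)-2$. Such an epoch consists of the steps of one visit to $v$ before the step that ends the visit. Since $v$ is unspoiled during these steps, the loss is at most $R_u$. The total for the round is at most $kR_u\le2w(u)$.

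The round therefore contributes at most $(5+5\cdot6+3\cdot2)\,w(u)=41\,w(u)$ to the bound of Theorem 3.2.

By induction down the hierarchy, one round of $X$ contains at most $R_X/R_u$ rounds of $u$. The components containing a fixed spanning-tree edge of length $a$ have distinct values $R_u$, all powers of two exceeding $a/2$. That edge thus contributes at most $4$ to $\sum_uw(u)/R_u$. One round of $X$, with all rounds nested in it, therefore contributes at most $164(n-1)R_X$.

*Lower bound on the optimum.* Fix an optimal schedule. For an interval $I$, let $\mathrm{OPT}(I)$ be its movement during $I$ plus its service and delay costs for the tasks released in $I$. This quantity is additive over disjoint intervals.

We claim that if the schedule stays in $u$ throughout a completed round $I$ of $u$, then $\mathrm{OPT}(I)\ge R_u$. We use induction on $|u|$. If the schedule moves between children of $u$, it pays at least $R_u$. Otherwise it stays in one child $v$. Because the round was completed, one of two things happened.

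- The child $v$ was spoiled at some $t\in I$. Let $\sigma$ be the first step of $I$. Each task released in $[\sigma,t]$ costs the schedule at least $c_q^t(v)\ge\Delta_q^t(v,u)$, so $\mathrm{OPT}(I)>R_u$.
- The child $v$ completed $R_u/R_v$ disjoint rounds inside $I$. By induction, each costs the schedule at least $R_v$.

This proves the claim. Taking $u=X$ shows that there are at most $\mathrm{OPT}/R_X+1$ rounds of $X$. Since $R_X\le\operatorname{diam}X$,
$$\mathrm{SWEEP}\le164(n-1)(\mathrm{OPT}+R_X)+3\,\mathrm{OPT}\le164\,n\,(\mathrm{OPT}+\operatorname{diam}X).\qquad∎$$

**Proof of Corollary 5.2.** Let $\rho$ be the relevant ratio. Let $\mathrm{OPT}_t$ be the optimal cost for the tasks released by step $t$, which is non-decreasing in $t$. While $\mathrm{OPT}_t=0$, serve every task at $x_0$ on release, at no cost.

Afterwards, divide time into maximal stages in which $G=2^{\lceil\log_2\mathrm{OPT}_t\rceil}$ is constant. In each stage, run a fresh copy of the algorithm from $x_0$ on the tasks released in that stage, restricted to the ball of radius $G$ around $x_0$. If the ball is a single point, serve tasks on release. This instance has optimum at most $G$ and diameter at most $2G$. If the copy were left to finish it, its expected cost would be $O(\rho G)$.

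At the first step of the next stage, return to $x_0$ and replay the walk of an optimal schedule for the tasks released before that step. Serve each leftover task at the point where that schedule serves it, and return to $x_0$. Movement and service cost at most $3G$. The delay of the leftover tasks is at most what the abandoned copy would have paid for them.

Each stage thus costs $O(\rho G)$ in expectation. The values of $G$ are distinct powers of two, all below $2\,\mathrm{OPT}$, so the total is $O(\rho)\,\mathrm{OPT}$. ∎

## Appendix D: Proofs for Section 6 (Advice and Prices)

**Proof of Theorem 6.1.** Simulate CLOCK and condition on its coins. For any schedule, define its *increment* in step $t$ as the sum of:

- the length of its walk;
- $c_q(x)-c_q(X)$ for each task $q$ that it serves, at a point $x$;
- $h_q(t+1)-h_q(t)$ for each task that it leaves pending.

The cost of a schedule equals the sum of its increments plus $\sum_qc_q(X)$.

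In each step we imitate either ADV or CLOCK, skipping tasks that we have already served. To change which one we imitate, we first visit all of $X$, serve every pending task at its cheapest point, and go to the position of the other schedule. This walk has length at most $\Gamma=n\operatorname{diam}X$. Our pending tasks are always among those of the imitated schedule. So our increment is at most its increment, plus $\Gamma$ in a step with a change.

Let $A_t$ and $B_t$ be the cumulative increments of the two schedules. Put $\eta=\varepsilon/\Gamma$ and
$$\Phi(A,B)=-\eta^{-1}\ln\big(e^{-\eta A}+e^{-\eta B}\big).$$
This function is concave, and its gradient is a probability vector $(p,1-p)$. Write $p_t$ and $\Phi_t$ for the values at $(A_t,B_t)$. In step $t$, imitate ADV with probability $p_t$, coupled with the previous step so that a change has probability $|p_t-p_{t-1}|$.

By concavity, the expected imitated increment is at most $\Phi_t-\Phi_{t-1}$. Along the segment from $(A_{t-1},B_{t-1})$ to $(A_t,B_t)$,
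$$|dp|=\eta\,p(1-p)\,|dA-dB|\le\eta\,d\Phi.$$
So changes cost at most $\varepsilon(\Phi_t-\Phi_{t-1})$ in expectation. Finally, $\Phi_T-\Phi_0\le\min\{A_T,B_T\}+\eta^{-1}\ln2$. Add $\sum_qc_q(X)$ and average over the coins of CLOCK. ∎

**Proof of Theorem 6.2.** *Upper bound.* Run CLOCK on the service costs $\theta c_q$. Its true cost is at most its cost on this inflated input. A schedule with true service cost $S$ has inflated service cost at most $\theta S$. Theorem 4.2 gives the bound.

*Lower bound.* Let $N=\min\{\lfloor\theta\rfloor,\lfloor n/2\rfloor\}$. Take two *sides* $\{a_1,\dots,a_N\}$ and $\{a'_1,\dots,a'_N\}$, together with $n-2N$ further points. Distinct points on the same side are at distance $1$, and all other distinct pairs are at distance $\theta$.

The input consists of independent blocks of $2N$ steps. In steps $i$ and $N+i$ of a block, the price is $1$ at $a_i$ and $a'_i$, and $\theta$ elsewhere. These prices are announced in advance.

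A *task for a point $p$* has service cost $1$ at $p$ and $\theta$ elsewhere, with a hard deadline at the end of its block. In step $1$ of a block, release one task for each point of both sides. In step $N+1$, choose a side by a fair coin and release a second task for each of its points.

An offline schedule sweeps the unchosen side in the first $N$ steps and the chosen side in the last $N$ steps. It pays at most $2\theta+2N$ for movement and $3N$ for service, so at most $7\theta$ per block.

Now fix an online algorithm and an index $i$. Consider its movement in steps $i$ and $N+i$, together with its service cost for the three tasks of index $i$. Each of these tasks costs at least $\theta$ unless it is served at its own point in step $i$ or $N+i$.

If the walk in step $i$ visits both $a_i$ and $a'_i$, the algorithm pays at least $\theta$. Otherwise it misses one of them, say $a_i$. With probability $1/2$, the later coin chooses the side of $a'_i$. The algorithm must then either visit both points in step $N+i$ or pay at least $\theta$ for one of the tasks. In both cases it pays at least $\theta$.

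These charges are disjoint for different $i$, so the expected cost per block is at least $N\theta/2$. Taking many blocks makes any additive constant negligible, and the competitive ratio is at least $N/14$. ∎
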